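# Ramanujan graphs with prescribed subgraphs, and sharpness of the diameter bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $d$-regular Ramanujan graph on $n$ vertices has diameter at most $2\log_{d-1}n+O(1)$. We show that this classical bound is attained up to an additive constant, for every $d\ge3$. The proof rests on a completion theorem: every balanced forest of maximum degree at most $d$ spans a $d$-regular bipartite Ramanujan multigraph. We also determine exactly which connected bipartite graphs occur inside arbitrarily large Ramanujan multigraphs. As a consequence, Kahale's vertex expansion bound $d/2$ is attained by simple Ramanujan graphs of every degree.

## 1. Introduction

Fix $d\ge3$ and put
$$q=d-1,\qquad s=q^{-1/2},\qquad x_0=2\sqrt q .$$
Graphs have no loops. As in [MSS4], they may have parallel edges unless they are called *simple*. We write $\lambda_j$ for the $j$-th largest eigenvalue or root. A connected $d$-regular graph is *Ramanujan* if its eigenvalues other than $\pm d$ lie in $[-x_0,x_0]$. A $d$-regular bipartite graph is Ramanujan exactly when $\lambda_2\le x_0$.

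### Previous results

*Diameter.* Every Ramanujan graph has diameter at most $2\log_q n+O(1)$, by Lubotzky, Phillips and Sarnak [LPS]; see also [CFM]. Lubetzky–Peres [LP] and Sardari [Sa] showed that almost all distances are only $(1+o(1))\log_q n$. This leaves the question whether the factor $2$ can be lowered.

Sardari proved that the bipartite LPS graphs have diameter at least $\frac43\log_q n-O(1)$, and conjectured that $\frac43$ is the true constant for LPS graphs. To my knowledge, no Ramanujan family with a constant above $\frac43$ was known, in any degree. Kamber and Varjú [KV] found larger ratios in the analogous lifting problem for $\mathrm{SL}_n(\mathbb Z)$.

*Subgraphs.* Marcus, Spielman and Srivastava [MSS1, MSS4] constructed bipartite Ramanujan graphs of all degrees and sizes, without prescribing subgraphs. Kahale [Ka] proved that small sets in Ramanujan graphs have vertex expansion at least $d/2-o(1)$. He also built *nearly* Ramanujan graphs containing $K_{2,d}$, where $d/2$ is attained. McKenzie and Mohanty [MM] gave nearly Ramanujan examples of high girth. Kamber and Kaufman [KK] gave exactly Ramanujan examples when $d-1$ is a prime power, with sets of size $O(\sqrt n)$.

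### New results

Let $\mathcal D(n,d)$ be the largest diameter of a $d$-regular bipartite Ramanujan graph on $n$ vertices. Put $b_r=1+q+\dots+q^r$ and $\ell=\lceil\log_2d\rceil$. Note that $2^\ell\le 2q$.

**Theorem 1.**

(a) For every even $n\ge4$,
$$2\log_q n-2\log_q\frac{4q}{q-1}<\mathcal D(n,d)<2\log_q n+2 .$$
Moreover $\mathcal D(n,d)=2r+2$ whenever $4b_r\le n\le q^{r+1/2}$. For $d\ge19$ this range is nonempty for every $r\ge 0$.

(b) For every $n$ divisible by $2^{\ell+1}$ there is a *simple* $d$-regular bipartite Ramanujan graph on $n$ vertices with diameter greater than $2\log_q n-8$.

(c) For every $g$ there are arbitrarily large simple $d$-regular bipartite Ramanujan graphs with girth at least $g$ and diameter at least $2\log_q n-O_{d,g}(1)$.

The upper bound in (a) is the classical one. The lower bounds come from the next theorem, whose edgeless case is the main theorem of [MSS4].

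**Theorem 2.** Let $F$ be a forest of maximum degree at most $d$, with a bipartition $V_1\sqcup V_2$ such that $|V_1|=|V_2|$. Then one can add edges between $V_1$ and $V_2$ to obtain a $d$-regular Ramanujan graph on the same vertex set.

For graphs with cycles there is a sharp threshold. Let $\rho(H)$ be the spectral radius of the non-backtracking matrix of $H$, with $\rho(H)=0$ if $H$ has no edges.

**Theorem 3.** For a finite connected bipartite graph $H$ of maximum degree at most $d$, the following are equivalent.

1. $\rho(H)\le\sqrt q$.
2. $H$ is a subgraph of arbitrarily large $d$-regular Ramanujan graphs.
3. For every sufficiently large even $n$, $H$ is an induced subgraph of a $d$-regular bipartite Ramanujan graph on $n$ vertices.

If $H$ is simple and $\rho(H)<\sqrt q$, the graphs in (2) can be taken simple.

The implication (2)⇒(1) is essentially known; compare [Ka, HMMP]. The converse is new.

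**Corollary 4.** For every $d\ge3$ there are arbitrarily large simple $d$-regular bipartite Ramanujan graphs with a nonempty set $S$ of at most $4q$ vertices such that every neighbour of $S$ has exactly two neighbours in $S$. In particular $|N(S)|=\frac d2|S|$. One may also require girth at least $g$, with $|S|=O_{d,g}(1)$.

All the graphs we construct are bipartite. We do not determine the extremal diameter of non-bipartite Ramanujan graphs, or the diameter of the LPS graphs.

### Method

The lower bound in Theorem 1(a) follows from Theorem 2 applied to two disjoint trees. Parts (b) and (c) use Sardari's way of finding distant vertices. Two vertices in one fibre of a covering are far apart unless the base has a short non-backtracking loop at their common image. Sardari controls such loops by a congruence, which gives the constant $\frac43$. But only loops at *one* vertex matter. Theorem 2 lets us make the ball around that vertex a tree containing a constant fraction of the graph, and this gives the constant $2$.

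Theorem 2 uses interlacing families [MSS1, MSS4] and the exterior power argument of Hall, Puder and Sawin [HPS]. The new step is Proposition 7. It bounds the *second* eigenvalue of some completion by the *first* root of a polynomial attached to randomly signed completions.

## 2. A comparison principle

Let $M$ be a real symmetric $n\times n$ matrix with $n\ge2$, and let $S,T$ be real $n\times m$ matrices. For $U\in O(m)$ put
$$A(U)=M+SUT^{\top}+TU^{\top}S^{\top},\qquad \chi_U(x)=\det(x-A(U)).$$
Write $Y=[S\ \ T]$ and $W_U=\begin{pmatrix}0&U\\U^{\top}&0\end{pmatrix}$. Then $A(U)=M+YW_UY^{\top}$ and $W_U^2=I$, and $W_U$ has eigenvalues $\pm1$, each $m$ times. For non-real $x$ it follows that
$$\chi_U(x)=(-1)^m\det(x-M)\det(Z-W_U),\qquad Z=Y^{\top}(x-M)^{-1}Y. \tag{1}$$

Call a random $U$ *admissible* if it is distributed as $R_1(\varepsilon_1)\cdots R_k(\varepsilon_k)$. Here $R_j(z)=I-(1-z)v_jv_j^{\top}$ for real unit vectors $v_j$, and the $\varepsilon_j\in\{\pm1\}$ are independent with arbitrary laws, possibly deterministic. So each factor is either the identity or a fixed reflection.

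A uniform permutation matrix is admissible, as observed in [MSS4]. Indeed, let $c_j=(1\,2)^{e_1}\cdots(j-1\ j)^{e_{j-1}}$, with independent $e_i\in\{0,1\}$ and $\Pr(e_i=1)=i/(i+1)$. Then $c_j(j)$ is uniform in $\{1,\dots,j\}$, so an independent product $c_m\cdots c_2$ is uniform. Uniform diagonal sign matrices and uniform signed permutation matrices are admissible too.

The next lemma is a variant of the real-rootedness theorems in [MSS4, HPS].

**Lemma 5.** If $U$ is admissible, then $\mathbb E\chi_U$ is real-rooted.

*Proof.* Suppose a polynomial $g(z_1,\dots,z_k)$ has degree at most $2$ in each variable and no zero on the closed unit polydisc. We claim that $\mathbb E g(\varepsilon)\ne0$. In one variable, $g(z)=g(0)(1+\alpha z)(1+\beta z)$ with $|\alpha|,|\beta|<1$. So $g(1)/g(-1)$ is a product of two numbers with positive real part, and is not in $(-\infty,0]$. Hence no convex combination of $g(1)$ and $g(-1)$ vanishes. Averaging one variable at a time proves the claim.

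Assume first that $Y$ has full column rank, and let $\operatorname{Im}x<0$. Then $\operatorname{Im}Z\succ0$. Since
$$(Z+i)(Z+i)^*-(Z-i)(Z-i)^*=4\operatorname{Im}Z,$$
the matrix $C=i(Z+i)^{-1}(Z-i)$ has norm less than $1$. Also
$$(Z-W_U)(I-iW_U)=(Z+i)(I-CW_U),\qquad\det(I-iW_U)=2^m.$$
By (1), $\mathbb E\chi_U(x)$ is a nonzero multiple of $\mathbb E\det(I-CW_U)$.

Put $U(z)=R_1(z_1)\cdots R_k(z_k)$ and $g(z)=\det(I-CW_{U(z)})$. On the closed polydisc $\|W_{U(z)}\|\le1$, so $g$ has no zero there. The matrix $W_{U(z)}$ is affine in each $z_j$, with a coefficient of rank at most $2$. So $g$ has degree at most $2$ in $z_j$, and the claim gives $\mathbb E\chi_U(x)\ne0$. As $\mathbb E\chi_U$ has real coefficients, it is real-rooted.

For general $Y$, apply this to $M\oplus0_{2m}$ and $\binom{Y}{\delta I_{2m}}$, and let $\delta\to0$. The limit is $x^{2m}\mathbb E\chi_U$. ∎

We use the following standard fact ([MSS1, §4], [Sr, §2]). Let $f,g$ be monic of the same degree, and suppose all their convex combinations are real-rooted. Then $f$ and $g$ have a common interlacing, so in particular
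$$\lambda_2(f)\le\lambda_1(g). \tag{2}$$
Moreover, $\lambda_j$ of any convex combination lies between $\lambda_j(f)$ and $\lambda_j(g)$.

**Lemma 6.** If $U$ is admissible, then for each $j$ some value $U_0$ of $U$ satisfies $\lambda_j(A(U_0))\le\lambda_j(\mathbb E\chi_U)$.

*Proof.* Fix the $\varepsilon_i$ one at a time. At each step, all convex combinations of the two conditional expectations are real-rooted by Lemma 5. So one choice does not increase $\lambda_j$. ∎

**Proposition 7.** Let $\Phi$ be the average of $\chi_U$ over all signed permutation matrices. Then some permutation matrix $P$ satisfies
$$\lambda_2(A(P))\le\lambda_1(\Phi).$$

*Proof.* Consider the $m$-dimensional standard representation of the symmetric group $\mathfrak S_{m+1}$. Transpositions act as reflections, and the restriction to $\mathfrak S_m$ is the permutation representation. So we may regard $\mathfrak S_{m+1}$ as a subgroup of $O(m)$ in which the stabiliser of $m+1$ is the group of permutation matrices.

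We first show, following [HPS], that the average of $\chi_U$ over $\mathfrak S_{m+1}$ is also $\Phi$. By (1), $\chi_U(x)$ is a fixed linear combination of minors of $W_U$. Each of these is zero or, up to sign, a product of two minors of $U$. Minors of $U$ are matrix coefficients of the exterior powers $\bigwedge^j\mathbb C^m$, $0\le j\le m$.

For both groups these exterior powers are irreducible and pairwise non-isomorphic. For $\mathfrak S_{m+1}$ they are the hook representations [FH, Proposition 3.12 and Exercise 4.6]. For signed permutations, the diagonal subgroup acts on the basis vectors $e_{i_1}\wedge\dots\wedge e_{i_j}$ by distinct characters, and the permutations act transitively on the basis lines of each degree. By Schur orthogonality, in both groups
$$\mathbb E\big[\det U_{I,J}\det U_{I',J'}\big]=\delta_{II'}\delta_{JJ'}\binom m{|I|}^{-1}.$$
So the two averages agree.

Now let $f_i$ be the average of $\chi_U$ over the coset of permutations sending $m+1$ to $i$. Then
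$$\Phi=\frac1{m+1}\sum_{i=1}^{m+1}f_i,\qquad f_{m+1}=\mathbb E\chi_P,$$
where $P$ is a uniform permutation matrix. Any convex combination of $f_i$ and $f_j$ equals $\mathbb E\chi_U$ for $U=(i\ j)^e\,(i\ \ m+1)\,P$, with a suitable independent $e\in\{0,1\}$. This $U$ is admissible, so (2) applies to every pair $f_i,f_j$.

Put $t=\min_j\lambda_1(f_j)$. Then $\lambda_2(f_i)\le t\le\lambda_1(f_i)$, so $f_i(t)\le0$ for every $i$. Hence $\Phi(t)\le0$, and
$$\lambda_2(f_{m+1})\le t\le\lambda_1(\Phi).$$
Now apply Lemma 6 with $j=2$. ∎

## 3. Completing a forest

The matching polynomial of a graph $J$ is
$$\mu_J(x)=\sum_{\mathcal M}(-1)^{|\mathcal M|}x^{|V(J)|-2|\mathcal M|},$$
where the sum is over matchings. We need the Heilmann–Lieb bound [HL] in the following form.

**Lemma 8.** Let $J$ have maximum degree at most $d$, and let $x\ge x_0$. Then $\mu_J(x)>0$. If $\deg u\le q$, then $\mu_{J-u}(x)/\mu_J(x)\le s$. If $u$ is the root of a complete $q$-ary tree of depth $k-1$ contained in $J$, then $\mu_{J-u}(x_0)/\mu_J(x_0)\ge sk/(k+1)$.

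*Proof.* Induct on the number of vertices, using
$$\frac{\mu_J}{\mu_{J-u}}=x-\sum_{\text{edges }uv}\frac{\mu_{J-u-v}}{\mu_{J-u}}.$$
Each $v$ has degree at most $q$ in $J-u$. So the right side is at least $x_0-ds>0$, and at least $x_0-qs=1/s$ if $\deg u\le q$. In the last case it is at most $x_0-qs(k-1)/k=(k+1)/(ks)$. ∎

Let $A_\sigma$ be the adjacency matrix of an edge set $E'$ with independent uniform signs. Let $X=\operatorname{diag}(x_v)$ and $\partial_v=\partial/\partial x_v$. For any symmetric $M$,
$$\mathbb E\det(X-M-A_\sigma)=\prod_{uv\in E'}(1-\partial_u\partial_v)\,\det(X-M). \tag{3}$$
To see this, average one sign at a time. The term linear in that sign vanishes, and the quadratic term is minus the principal minor omitting $u,v$.

The determinant is affine in each $x_v$, so only matchings in $E'$ contribute to (3). For $M=0$ and $X=xI$ we obtain the matching polynomial, which is the Godsil–Gutman identity [GG].

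Let $H$ be a bipartite graph with equal sides and maximum degree at most $d$. Give each vertex $v$ exactly $d-\deg_Hv$ *stubs*. Both sides have the same number $m$ of stubs. Take $M=A_H$. Let $S$ have one column for each stub in $V_1$, equal to the indicator vector of its vertex, and define $T$ likewise for $V_2$.

Then $A(P)$ is the adjacency matrix of the $d$-regular bipartite graph $G_P\supseteq H$ obtained by joining stubs according to $P$. A uniform signed permutation chooses $P$ uniformly and gives the new edges independent uniform signs.

**Proof of Theorem 2.** Take $H=F$. Every induced subgraph of $F$ has characteristic polynomial equal to its matching polynomial. So (3) gives $\Phi=\mathbb E_P\,\mu_{G_P}$. By Lemma 8, $\Phi>0$ on $[x_0,\infty)$. Proposition 7 gives $P$ with $\lambda_2(G_P)<x_0$. ∎

## 4. Covers and the diameter

A signing $\sigma$ of $G$ defines a double cover, whose spectrum is the union of the spectra of $G$ and $A_\sigma$ (see [MSS1]). If $G$ is bipartite Ramanujan and $\lambda_1(A_\sigma)\le x_0$, the cover is bipartite Ramanujan.

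Suppose we prescribe some signs and choose the others uniformly. Lemma 6, with $U$ diagonal and $j=1$, gives the following criterion.

> (∗) If $\mathbb E\det(x-A_\sigma)$ has no root in $[x_0,\infty)$, then the prescribed signs extend to a signing whose cover is Ramanujan.

**Lemma 9.** Every $d$-regular bipartite Ramanujan graph has a simple Ramanujan cover of degree $2^\ell$. For each $g$, that cover has a Ramanujan cover of degree $O_{d,g}(1)$ and girth at least $g$.

*Proof.* Pair up parallel edges as far as possible, and give the edges of each pair opposite signs. They cancel in $A_\sigma$. The expected polynomial is therefore the matching polynomial of the graph of unpaired edges, and (∗) applies by Lemma 8. An edge multiplicity $k$ becomes at most $\lceil k/2\rceil$ in the cover. After $\ell$ steps the graph is simple.

Next let $\mathcal C$ be a family of vertex-disjoint cycles in a simple bipartite Ramanujan graph $G$. Prescribe signs on them so that each has sign product $-1$. Expanding the determinant gives
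$$\mathbb E\det(x-A_\sigma)=\sum_{\mathcal C'\subseteq\mathcal C}2^{|\mathcal C'|}\mu_{G-V(\mathcal C')}(x),$$
which is positive for $x\ge x_0$. So $G$ has a Ramanujan double cover in which every cycle of $\mathcal C$ lifts to a single cycle of twice the length.

Suppose $G$ has girth $k$. Colour its $k$-cycles with $kd^k$ colours so that cycles of one colour are disjoint. In any cover, each $k$-cycle projects isomorphically to a $k$-cycle of $G$, and those lying over one colour are disjoint. Taking one double cover per colour therefore removes all $k$-cycles. Repeat until the girth is at least $g$. ∎

Let $B_r$ be the ball of radius $r$ in the $d$-regular tree. Its two colour classes have sizes $b_r$ and $b_{r-1}$, where $b_{-1}=0$. The next lemma is the fibre argument from [Sa].

**Lemma 10.** Suppose a $d$-regular bipartite graph contains $B_r$ with centre $v$. Then in any cover, distinct lifts of $v$ are at distance at least $2r+2$.

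*Proof.* A geodesic between two lifts projects to a non-backtracking walk from $v$ to $v$, of even length $2k>0$. Its two halves give distinct non-backtracking walks of length $k$ from $v$ with the same endpoint. Vertices of depth less than $r$ have all their edges in $B_r$. So if $k\le r$, both walks lie in the tree $B_r$, which is impossible. ∎

**Proof of Theorem 1.** For (b), put $n_0=n/2^\ell$ and take $r$ maximal with $2b_r\le n_0$. Add isolated vertices to $B_r$ until each side has $n_0/2$ vertices, and complete this forest by Theorem 2. The simple cover from Lemma 9 has $n$ vertices, and diameter at least $2r+2$ by Lemma 10. Since
$$n<2q\cdot2b_{r+1}<8q^{r+2}\le q^{r+5},$$
this proves (b). Passing to the further cover in Lemma 9 proves (c).

For (a), let $n\ge4b_r$ be even. Here we prescribe the two lifted balls directly. Apply Theorem 2 to two disjoint copies of $B_r$ with centres on the same side, padded with isolated vertices. In the completion, the balls of radius $r$ about the two centres are disjoint, and the centres are at even distance. So $\mathcal D(n,d)\ge2r+2$. For the largest such $r$ we have $n<4q^{r+2}/(q-1)$, which gives the lower bound.

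For the upper bound we recall the argument of [LPS]. Let $u,v$ be at distance $k+2$ with $k\ge 0$, and let $T_k$ be the Chebyshev polynomial of the first kind. The $(u,v)$ entry of $T_k(A/x_0)$ is zero. The eigenvalues $\pm d$ contribute $(q^{k/2}+q^{-k/2})/n$ to this entry, and the others together contribute at most $1$ in absolute value. Hence $q^{k/2}<n$. If $n\le q^{r+1/2}$, this gives $\mathcal D(n,d)<2r+3$. ∎

## 5. Subgraphs with cycles

Let $H$ be as in Theorem 3, and put
$$D=\operatorname{diag}(d-\deg_Hv),\qquad K_\theta=x_0I-\theta A_H-sD\quad(0\le\theta\le1).$$
Let $H_\infty$ be the $d$-regular graph obtained by attaching an infinite tree at each stub. Let $H_r$ be the part of $H_\infty$ within distance $r$ of $H$. Attaching finite trees creates no cyclically non-backtracking closed walks, so it does not change $\rho$.

**Lemma 11.** We have $\rho(H)\le\sqrt q$ if and only if $K_1\succeq0$. If $\rho(H)<\sqrt q$, then $K_1\succ0$.

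*Proof.* Put $Q(t)=t^{-1}I-A_H+t(qI-D)$, so that $Q(s)=K_1$. The Ihara–Bass formula [Ba] for the non-backtracking matrix $B$ reads
$$\det(I-tB)=(1-t^2)^{|E|-|V|}\det(tQ(t)).$$
The matrix $Q(t)$ is positive definite for small $t>0$, and $Q'(t)\prec0$ on $(0,s)$. So $K_1\succeq0$ exactly when $Q$ is nonsingular on $(0,s)$, that is, when $B$ has no real eigenvalue above $\sqrt q$. By Perron–Frobenius this means $\rho(H)\le\sqrt q$. If the inequality is strict, $Q(s)$ is nonsingular too. ∎

### 5.1 Necessity

Clearly (3) implies (2) in Theorem 3. To prove that (2) implies (1), suppose $f^{\top}K_1f<0$. For $0<t<s$, extend $f$ to $H_\infty$ by giving it the value $t^kf(v)$ at depth $k$ below $v$. The extension is square-summable. Summing a geometric series, the quadratic form of $x_0-A_{H_\infty}$ on it equals
$$f^{\top}\Big(x_0-A_H-\frac{2t}{1+t\sqrt q}\,D\Big)f .$$
This is negative for $t$ close to $s$. Truncating, we get $\lambda_1(H_r)>x_0$ for some $r$.

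Suppose $H$ lies in a $d$-regular Ramanujan graph $G$ on $n$ vertices. The inclusion extends to a locally injective map $H_r\to G$; let $V'$ be the vertex set of its image. Distinct walks from a fixed vertex have distinct images, so
$$\lambda_1(H_r)\le\lambda_1(G[V'])\le x_0+d|V'|/n .$$
The last inequality follows by splitting off the constant component of a vector supported on $V'$. Since $|V'|\le|V(H_r)|$, this bounds $n$.

### 5.2 Sufficiency

Assume $\rho(H)\le\sqrt q$. Replace $H$ by $H_1$, so that the original graph is induced in any completion. If one side is larger, it has more stubs, and we attach a leaf to one of them. Repeating this, we may assume that each side has $h\ge1$ vertices and $a$ stubs.

Add $N$ isolated vertices to each side, so that $m=a+dN$. Let $\Phi_\theta$ be the polynomial of Proposition 7 with $M=\theta A_H$, extended by zero, and with $S,T$ given by the stubs. We will prove that for all large $N$,
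$$\Phi_\theta(x_0)>0\qquad\text{for all }\theta\in[0,1]. \tag{4}$$

This suffices. The $\Phi_\theta$ are monic, real-rooted and continuous in $\theta$. Also $\Phi_0$ is an average of matching polynomials, so $\lambda_1(\Phi_0)<x_0$. By (4) no root crosses $x_0$. Hence $\lambda_1(\Phi_1)<x_0$, and Proposition 7 gives the required graph on $2h+2N$ vertices.

**A formula for $\Phi_\theta$.** Define a linear functional on polynomials of degree at most $m$ in each of $y,z$ by
$$\Lambda[y^iz^j]=\delta_{ij}(-1)^j\binom mj^{-1}.$$
A uniform permutation matches a given $j$-set of stubs onto a given $j$-set on the other side with probability $\binom mj^{-1}$. Also, $1+y\partial_v$ shifts $x_v$ by $y$ in a polynomial that is affine in $x_v$. Averaging (3) over $P$ therefore gives
$$\Phi_\theta(x_0)=\Lambda\big[p_\theta(y,z)\,(x_0+dy)^N(x_0+dz)^N\big],$$
where
$$p_\theta(y,z)=\det(x_0-\theta A_H+yD_1+zD_2).$$
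This determinant is over $V(H)$, and $D=D_1+D_2$ is the splitting of $D$ by sides.

Put $c=x_0-ds=(d-2)s$, and set
$$\xi=\frac{x_0+dy}{c},\qquad\eta=\frac{x_0+dz}{c},\qquad I(i,j)=\Lambda[\xi^i\eta^j].$$
Note that $I(i,j)=I(j,i)$, and that $\xi=\eta=1$ at $y=z=-s$.

**Lemma 12.** There are positive numbers $w=w(N)$ and $\Delta=\Delta(N)$ such that, as $N\to\infty$,
$$I(N+i,N+j)=w+(i+j)\Delta+o(\Delta)\qquad(0\le i,j\le h).$$

*Proof. Step 1: recurrences.* Checking on monomials shows that
$$\Lambda[(y\partial_y-z\partial_z)f]=0,\qquad \Lambda[(\partial_y+mz-z^2\partial_z)f]=0 .$$
Put $\gamma=x_0/c=2q/(d-2)$, so that $(d/c)^2=\gamma^2+q$. For $f=\xi^i\eta^j$ with $i,j<m$, the two identities become
$$(i-j)I(i,j)=\gamma\big(iI(i-1,j)-jI(i,j-1)\big), \tag{5}$$
$$i(\gamma^2+q)I(i-1,j)+(m-j)I(i,j+1)-\gamma(m-2j)I(i,j)-j\gamma^2I(i,j-1)=0 .$$
Combining them gives
$$(m-j)I(i,j+1)=\gamma(m-i-j)I(i,j)-qi\,I(i-1,j). \tag{6}$$

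For $i=\lceil k/2\rceil$ and $j=\lfloor k/2\rfloor$, put $w_k=I(i,j)$ and $\Delta_k=w_{k+1}-w_k$. Then $w_0=1$ and $\Delta_0=\gamma-1>0$. By the symmetry of $I$, (6) says that
$$\Delta_k=\alpha_k\Delta_{k-1}+\beta_kw_k,\qquad \alpha_k=\frac{qi}{m-j},\quad \beta_k=\frac d{d-2}\cdot\frac{m-qi-j}{m-j}. \tag{7}$$
For $k\le2N$ we have $\beta_k\ge(2N-k)/m\ge0$, so $w_k>0$ and $\Delta_k>0$ by induction. When $|k-2N|$ is bounded, $\alpha_k=1+O(1/m)$ and $\beta_k=O(1/m)$. Set $w=w_{2N}$ and $\Delta=\Delta_{2N}$.

*Step 2: $w/m=o(\Delta)$.* Fix a positive integer $L$. For large $N$, (7) gives $\Delta_k\le2\Delta$ for $2N-L\le k\le2N$. Hence $w_{2N-L}\ge w-2L\Delta$, and
$$2\Delta\ge\Delta_{2N-L}\ge\frac Lm\,(w-2L\Delta).$$
So $\liminf m\Delta/w\ge L/2$. Since $L$ is arbitrary, $w/m=o(\Delta)$.

*Step 3: linear approximation.* Let $I^*$ be the maximum of $|I|$ on the box $[N,N+h]^2$. By (7),
$$w_{2N+k}=w+k\Delta+O(I^*/m)\qquad(0\le k\le2h).$$
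By (5), $I(i-1,j)-I(i,j-1)=O(I^*/m)$ for $N<i,j\le N+h$. Moving along antidiagonals of the box, we obtain
$$I(N+i,N+j)=w+(i+j)\Delta+O(I^*/m).$$
This implies $I^*=O(w+\Delta)$. By Step 2 the error is $o(\Delta)$. ∎

**Proof of (4).** Write $p_\theta=\sum_{0\le i,j\le h}c_{ij}(\theta)\xi^i\eta^j$. The coefficients are bounded on $[0,1]$. Evaluating $p_\theta$ and its first derivatives at $y=z=-s$ gives
$$\sum c_{ij}=\det K_\theta,\qquad \sum(i+j)c_{ij}=\kappa(\theta):=\frac cd\sum_vD_{vv}\det K_\theta^{(v)},$$
where $K_\theta^{(v)}$ omits row and column $v$. By Lemma 12, uniformly in $\theta$,
$$c^{-2N}\Phi_\theta(x_0)=w\det K_\theta+\Delta\big(\kappa(\theta)+o(1)\big). \tag{8}$$

We have $K_0\succ0$, and $K_1\succeq0$ by Lemma 11. So $K_\theta\succ0$ for $\theta<1$. Since $H$ is connected, Perron–Frobenius shows that the kernel of $K_1$ is zero or spanned by a strictly positive vector. Hence every $K_1^{(v)}$ is positive definite too.

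Finally $D\ne0$, because a $d$-regular graph has $\rho=q$. So $\kappa$ is positive and continuous on $[0,1]$, while $\det K_\theta\ge0$. Now (8) gives (4). This proves that (1) implies (3) in Theorem 3. ∎

### 5.3 Simple hosts

Let $H$ be simple with $\rho(H)<\sqrt q$. By Lemma 11, $\det K_\theta$ is bounded below by a positive constant on $[0,1]$. Fix a large $r\ge1$. By §5.2 there are arbitrarily large bipartite Ramanujan graphs $G\supseteq H_r$.

Every edge of $H_r$ has an endpoint of degree $d$ in $H_r$, so it has no parallel edge in $G$. Give paired parallel edges opposite signs, as in Lemma 9, and let $G'\supseteq H_r$ be the graph of unpaired edges. Give the edges of $H$ weight $\theta$, and sign the other edges of $G'$ uniformly. Let $\Psi_\theta$ be the expected characteristic polynomial, and put $J=G'-V(H)$. By (3),
$$\frac{\Psi_\theta(x_0)}{\mu_J(x_0)}=\sum_{\mathcal M}(-1)^{|\mathcal M|}\det\big(x_0-\theta A_{H-V(\mathcal M)}\big)\,\frac{\mu_{J-V(\mathcal M)}(x_0)}{\mu_J(x_0)},$$
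where $\mathcal M$ ranges over matchings of edges between $H$ and $J$.

The endpoints of these edges in $J$ are roots of disjoint complete $q$-ary trees of depth $r-1$. Deleting them one at a time and using Lemma 8, we see that the last ratio is $s^{|\mathcal M|}+O_{H,d}(1/r)$. So the sum equals $\det K_\theta+O_{H,d}(1/r)$. For $r$ large, this is positive for all $\theta$ and all $G$.

The continuity argument after (4) now gives $\lambda_1(\Psi_1)<x_0$. By (∗), $G$ has a Ramanujan double cover in which all edges of $H$ have sign $+1$ and each multiplicity $k$ drops to at most $\lceil k/2\rceil$. This cover again contains $H_r$. After $\ell$ such steps the graph is simple. This completes the proof of Theorem 3. ∎

**Proof of Corollary 4.** The square of the non-backtracking matrix of $K_{2,d}$ has all row sums equal to $q$, so $\rho(K_{2,d})=\sqrt q$. By Theorem 3 there are arbitrarily large bipartite Ramanujan graphs containing $K_{2,d}$. Its two vertices of degree $d$ have no further edges. Take a cover from Lemma 9, and let $S$ be the preimage of these two vertices. Every neighbour of $S$ sends exactly two edges to $S$, and the cover is simple. Finally, $|S|$ is twice the degree of the cover, which is $2^{\ell+1}\le4q$ for the first cover and $O_{d,g}(1)$ for the second. ∎
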